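\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\op}{\operatorname}
\newcommand{\GL}{\op{GL}}
\newcommand{\Hh}{\op{H}}
\newcommand{\Hb}{\op{H}^\bullet}
\newcommand{\Pic}{\op{Pic}}
\newcommand{\Gal}{\op{Gal}}
\newcommand{\res}{\op{res}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}

\begin{document}

\title{Quillen's conjecture fails for every ring of $S$-integers}
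\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20G10 (11F75, 11R18, 19F15)}
\keywords{group cohomology, Quillen conjecture, Hecke operators, Smith theory,
Hilbert symbol, cyclotomic fields}

\begin{abstract}
Quillen conjectured that the mod $\ell$ cohomology of $\GL_n$ over a ring of
$S$-integers in a number field is free over the ring of Chern classes, provided
the ring contains $1/\ell$ and $\zeta_\ell$. Counterexamples were known for a few
particular rings. We show that the conjecture fails for every such ring, starting
from a rank which depends only on $\ell$: it fails for all $n\geq\ell$ if
$\ell\geq7$, and for all $n\geq 16,27,25$ if $\ell=2,3,5$, respectively. There are
two obstructions, one coming from the Hilbert symbol and one from Hecke operators
and class groups, and at least one of them is always present. For the rings
$\cO_K[1/\ell]$ with $K$ a CM field and $\ell=11$ or $\ell\geq17$, the conjecture
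fails for all $n\geq2$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\ell$ be a prime, let $K$ be a number field containing a primitive $\ell$-th
root of unity $\zeta_\ell$, and let $S$ be a finite set of places of $K$ containing
the infinite places and those over $\ell$. These assumptions are in force
throughout the paper. An embedding $K\subset\C$ makes
$\Hb(\GL_n(\cO_{K,S});\F_\ell)$ a module over the Chern-class ring
$\F_\ell[\op{c}_1,\dots,\op{c}_n]$. In 1971, Quillen conjectured that this module is
free \cite[Conjecture 14.7]{quillen}.

The conjecture is true in a few cases of small rank. It is false in large rank for
$\Z[1/2]$, $\Z[\zeta_3,1/3]$ and $\Z[i,1/2]$, cf.\ \cite{dwyer,anton99,henn19}. The
proofs use explicit \'etale models which are special to these rings, and to our
knowledge there was no counterexample for any other number ring. Wendt \cite{wendt}
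investigated the function field analogue for $\GL_3$ of elliptic curves, and
conjectured that in the function field setting failure is the generic behaviour. Our
main result is that in Quillen's original setting no ring escapes, and that the
failure begins in a rank bounded independently of $K$ and $S$. Set
\[
n_2=16,\qquad n_3=27,\qquad n_5=25,\qquad n_\ell=\ell\quad\text{for }\ell\geq7.
\]

\begin{theorem}\label{thm:main}
For all $K$, $S$ and $\ell$ as above and all $n\geq n_\ell$, the cohomology
$\Hb(\GL_n(\cO_{K,S});\F_\ell)$ is not a free
$\F_\ell[\op{c}_1,\dots,\op{c}_n]$-module.
\end{theorem}

The proof distinguishes two cases, according to the number of finite places in $S$.
If there are at least two, the reciprocity law no longer forces the Hilbert symbol at
one of them to vanish on $\op{K}_2(\cO_{K,S})$. For odd $\ell$ this produces either a
torsion class of degree $2$, or a class of degree $2\ell$ on the split tori which
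would extend to $\GL_n$ if the cohomology were free, but which does not extend.

\begin{theorem}\label{thm:two}
Assume that $S$ contains at least two finite places. Then Quillen's conjecture fails
for all $n\geq\ell$ if $\ell$ is odd, and for all $n\geq9$ if $\ell=2$.
\end{theorem}

The second obstruction comes from Hecke operators. On a torsion-free cohomology ring,
the Hecke operator of a principal prime acts as multiplication by $n$. Smith theory
produces other eigenvalues from class groups of Kummer extensions.

\begin{theorem}\label{thm:class}
Let $L/K$ be a Galois extension of degree $d>1$ which is obtained by successively
adjoining $\ell$-th roots of $S$-units. Assume that $\Pic(\cO_{L,S})$ contains an
element of order prime to $\ell$ with trivial stabilizer in $\Gal(L/K)$. Then for all
$n\geq d$ the module $\Hb(\GL_n(\cO_{K,S});\F_\ell)$ has non-zero torsion over the
Chern-class ring.
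\end{theorem}

If $S$ contains only one finite place, we find such an $L$ of degree at most $n_\ell$
inside $K(\mu_{\ell^\infty})$. This requires a statement on cyclotomic fields, proved
in the appendix: for $k\geq2$ and $\ell^k>32$, the prime-to-$\ell$ part of the class
number grows from $\Q(\zeta_{\ell^{k-1}})$ to $\Q(\zeta_{\ell^k})$.

In the range $n<\ell$ the Hecke obstruction can be combined with cusp forms instead
of class groups. This decides the conjecture in all ranks for a family of rings which
contains the standard examples $\Z[\zeta_\ell,1/\ell]$ for all but five primes.

\begin{theorem}\label{thm:cm}
Let $\ell=11$ or $\ell\geq17$, and let $K$ be a CM field containing $\zeta_\ell$.
Then Quillen's conjecture for $\GL_n(\cO_K[1/\ell])$ holds if and only if $n=1$.
\end{theorem}

The reformulations of the conjecture in \cite{rahm:wendt} and
\cite[Section 8.4]{wendt} assume $n<\ell$. This hypothesis simplifies the structure of
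finite subgroups and excludes the counterexamples known at the time.
Theorem~\ref{thm:main} shows that for $\ell\geq7$ it is a necessary condition for
freeness over every ring.

\subsection{Disclaimer}
We do not determine the first rank in which the conjecture fails for a general ring,
and we do not claim that the numbers $n_\ell$ are optimal. For the single ring
$\Z[1/2]$, the bound $14$ of Henn and Lannes \cite{henn:lannes} is better than ours.
The appendix uses published tables for nine small relative class numbers and for the
irregular primes below $1000$. There are no new machine calculations, and the
computations of \cite{wendt} are not used.

\subsection{Structure of the paper}
Section~\ref{sec:rec} collects the tools from equivariant cohomology. The two
obstructions are constructed in Sections~\ref{sec:hilbert} and \ref{sec:hecke}, and
Section~\ref{sec:cusp} supplies the cusp forms for Theorem~\ref{thm:cm}. In
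Section~\ref{sec:quillen} we compare with earlier work and prove the four theorems.
The class number estimates are in Appendix~\ref{sec:app}.

\section{Recollections on equivariant cohomology}\label{sec:rec}

We write $R=\cO_{K,S}$ and $\Gamma=\GL_n(R)$. For a finite extension $L/K$, the ring
$\cO_{L,S}$ is the integral closure of $R$ in $L$. Cohomology has
$\F_\ell$-coefficients unless others are indicated. The cohomology of a groupoid is
that of its classifying space, i.e., the product of the cohomologies of the
automorphism groups over the isomorphism classes of objects.

\subsection{Finiteness}
Call a group \emph{admissible} if it acts on a contractible CW-complex with finite
stabilizers and finitely many orbits of cells. The $S$-arithmetic subgroups of
semisimple groups over number fields are admissible, by the construction of Borel and
Serre \cite{borel:serre}; so are finitely generated abelian groups. Admissibility
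passes to finite products, to subgroups of finite index and to extensions with finite
kernel.

\begin{lemma}\label{lem:adm}
Let $P_1,\dots,P_r$ be non-zero finitely generated projective modules over rings
$R_j=\cO_{L_j,S}$. Let $G=\prod_j\GL(P_j)$, and let $Z$ be a subgroup of the group
$U=\prod_jR_j^\times$ of scalars. Then $G/Z$ is admissible.
\end{lemma}

\begin{proof}
The map $\det\colon U\to U$ has finite kernel and cokernel. Hence
$G/Z\to G/U\times U/\det Z$ has finite kernel and image of finite index. The group
$G/U$ is a product of $S$-arithmetic subgroups of projective linear groups.
\end{proof}

\subsection{Transfer and the $T$-functor}
A finite covering $\pi$ has a transfer map $\pi_!$, which is compatible with base
change and with Steenrod operations.

\begin{lemma}\label{lem:transfer}
Let $H\subset G$ be a subgroup of finite index. If some central element $g\in G$ of
order $\ell$ is not in $H$, the transfer $\Hb(H)\to\Hb(G)$ is zero.
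\end{lemma}

\begin{proof}
It factors through the transfer from $H$ to $H\times\langle g\rangle$. For this
inclusion, restriction is surjective, and restriction followed by transfer is
multiplication by $\ell$.
\end{proof}

Let $V=\Z/\ell$. Lannes' functor $T_V$ is the left adjoint of $\Hb(V)\otimes-$ on
unstable modules over the Steenrod algebra. We use the following theorem of Lannes,
cf.\ \cite[Theorem 0.2 and Appendix]{henn96}.

\begin{theorem}\label{thm:lannes}
Let $G$ be admissible. The multiplication maps $V\times\op{C}_G(\varphi)\to G$ induce
by adjunction an isomorphism $T_V\Hb(G)\cong\prod_\varphi\Hb(\op{C}_G(\varphi))$,
where $\varphi$ runs over the conjugacy classes of homomorphisms $V\to G$.
\end{theorem}

\subsection{Restriction to split tori}
Let $\cD$ be the groupoid whose objects are the ordered decompositions
$R^n=L_1\oplus\dots\oplus L_n$ into summands of rank one, with morphisms given by
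elements of $\Gamma$. All its automorphism groups are $(R^\times)^n$. Define
$\cD_{ij}$ in the same way, with $L_i$ and $L_j$ replaced by one summand of rank two.
The restriction map factors as
\[
\res\colon\Hb(\Gamma)\to\Hb(\cD_{ij})\to\Hb(\cD).
\]
The symmetric group $\Sigma_n$ acts on $\cD$ and fixes the image of $\res$. The first
Chern classes of the $L_i$ make $\Hb(\cD)$ a module over
$\mathsf P=\F_\ell[x_1,\dots,x_n]$, and we identify the Chern-class ring $\mathsf C$
with the symmetric polynomials in $\mathsf P$. Since $R^\times$ is the product of a
free abelian group and a group of roots of unity containing $\mu_\ell$, the
$\mathsf P$-module $\Hb(\cD)$ is free.

The first part of the next statement is a form of the detection argument of Henn,
Lannes and Schwartz \cite{hls}. The second is the lemma of Chang and Skjelbred
\cite{chang:skjelbred}, adapted to our situation.

\begin{proposition}\label{prop:loc}
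\begin{enumerate}
\item The kernel of $\res$ is the $\mathsf C$-torsion submodule of $\Hb(\Gamma)$.
\item Assume that $\Hb(\Gamma)$ is free over $\mathsf C$. If $\Theta\in\Hb(\cD)$ is
$\Sigma_n$-invariant and lies in the image of $\Hb(\cD_{ij})$ for all $i<j$, then
$\Theta$ lies in the image of $\res$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a finite-dimensional contractible $\Gamma$-complex $X$ with finite
stabilizers. The diagonal subgroup $E=\mu_\ell^n$ of $\GL_n(\C)$ acts from the right
on $M=\Gamma\backslash(X\times\GL_n(\C))$. We view $\mathsf P$ as the subring of
$\Hb(E)$ generated by the Chern classes of the coordinate characters.

Let $E'\subset E$ be a subgroup, with centralizer $G'$ in $\GL_n(\C)$. The class of
$(x,g)$ is fixed by $E'$ exactly if $\varphi(e)=geg^{-1}$ defines a homomorphism
$\varphi\colon E'\to\Gamma$ whose image fixes $x$. Therefore
\[
M^{E'}\cong\coprod_\varphi\op{C}_\Gamma(\varphi)\backslash(X^\varphi\times G'),
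\]
where $\varphi$ runs over the $\Gamma$-conjugacy classes of homomorphisms which are
conjugate in $\GL_n(\C)$ to the inclusion. Since $R$ contains $1/\ell$ and
$\zeta_\ell$, such a homomorphism is the same as a decomposition of $R^n$ into
eigenmodules of prescribed ranks. Let $\cD_{E'}$ be the groupoid of these
decompositions. The spaces $X^\varphi$ are mod $\ell$ acyclic by Smith theory, so the
Leray--Hirsch theorem for $BE\to BG'$ gives
\[
\Hb_E(M^{E'})\cong\Hb(\cD_{E'})\otimes_{\Hb(BG')}\Hb(E),
\]
compatibly with restriction. In particular,
\[
N:=\Hb_E(M)\cong\Hb(\Gamma)\otimes_{\mathsf C}\Hb(E),\qquad
N_0:=\Hb_E(M^E)\cong\Hb(\cD)\otimes_{\mathsf P}\Hb(E).
\]

For a prime ideal $\fq\subset\mathsf P$, let $E'$ be the common kernel of the
characters of $E$ whose Chern class lies in $\fq$. The localization theorem
\cite[\S4]{quillen} says that $N_\fq\cong\Hb_E(M^{E'})_\fq$. Taking $\fq=0$ shows that
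$N\to N_0$ has torsion kernel and cokernel. Since $\Hb(\Gamma)$ embeds in $N$, since
$\mathsf P$ is integral over $\mathsf C$, and since $\Hb(\cD)$ is torsion-free, we get
(1).

In (2), the $\mathsf P$-module $N$ is free. Hence
$N\subset N_0\subset N\otimes\op{Frac}(\mathsf P)$, and $N=\bigcap N_\fq$ over the
primes of height one. For such a prime, $E'$ has index at most $\ell$ in $E$, so
$\cD_{E'}$ is either $\cD$ or one of the $\cD_{ij}$. It follows that
$\Theta\otimes1\in N$. Applying a $\mathsf P$-linear retraction
$\Hb(E)\to\mathsf P$, we can write $\Theta=\sum p_r\res(f_r)$ with
$p_r\in\mathsf P$. Now multiply by $x_1^{n-1}x_2^{n-2}\cdots x_{n-1}$ and take the
alternating sum over $\Sigma_n$. The result is
$\mathsf v\Theta=\mathsf v\sum p'_r\res(f_r)$, with $\mathsf v$ the Vandermonde
determinant and $p'_r\in\mathsf C$. We can cancel $\mathsf v$.
\end{proof}

\section{Cohomology classes from the Hilbert symbol}\label{sec:hilbert}

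Fix a finite place $v\in S$. Identify $\mu_\ell$ with $\F_\ell$ by means of
$\zeta_\ell$, and write $\Hb(K_v)$ for Galois cohomology. We have Kummer classes
$(a)\in\Hh^1(K_v)$ and the isomorphism $\op{inv}\colon\Hh^2(K_v)\cong\F_\ell$. The
Hilbert symbol, written additively, is $(a,b)_v=\op{inv}((a)\cup(b))$.

\subsection{\'Etale Chern classes}
A representation of a discrete group $G$ over $K_v$ has \'etale Chern classes
$\op{c}_i^{\rm et}$, of total degree $2i$ in $\Hb(G)\otimes\Hb(K_v)$. They are natural
in $G$ and satisfy the Whitney sum formula, cf.\ \cite{grothendieck} and
\cite[II.1]{soule}. For a character $t\colon G\to K_v^\times$, the Kummer sequence
gives
\[
\op{c}_1^{\rm et}(t)=z(t)+\kappa(t),\qquad z(t)\in\Hh^2(G),\quad
\kappa(t)\in\Hh^1(G)\otimes\Hh^1(K_v).
\]
Here $\kappa(t)$ is the homomorphism $g\mapsto(t(g))$, and $z(t)$ is the obstruction to
finding an $\ell$-th root of $t$ with values in $\overline{K}_v^\times$. Thus $z(t)$ is
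additive in $t$, vanishes if $G$ is free abelian, and is non-zero for a faithful
character of $\Z/\ell$.

Write $\int_v\colon\Hb(G)\otimes\Hb(K_v)\to\Hb(G)$ for the map which applies
$\op{inv}$ to the component in $\Hb(G)\otimes\Hh^2(K_v)$. The summand $L_i$ gives
classes $z_i$ and $\kappa_i$ on $\cD$. We will use the two classes
\[
y=\int_v\op{c}_2^{\rm et}\in\Hh^2(\Gamma),\qquad
\Theta=\sum_{i=1}^nz_i^{\ell-1}\int_v\kappa_i^2\in\Hh^{2\ell}(\cD).
\]
Let $(u_r)$ be a basis of $R^\times/\ell$ with dual basis $(\alpha_r)$ of
$\Hh^1(R^\times)$, and let $\alpha_{r,i}$ be the class $\alpha_r$ on the $i$-th factor
of a split torus. Then $\kappa_i=\sum_r\alpha_{r,i}\otimes(u_r)$, and therefore
\begin{equation}\label{eq:y}
\res(y)=\sum_{i<j}\int_v\kappa_i\kappa_j
=-\sum_{i<j}\sum_{r,s}(u_r,u_s)_v\,\alpha_{r,i}\alpha_{s,j}.
\end{equation}

\begin{lemma}\label{lem:extend}
The class $\Theta$ is $\Sigma_n$-invariant and lies in the image of $\Hb(\cD_{ij})$
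for all $i<j$.
\end{lemma}

\begin{proof}
Invariance is clear. Let $I$ be the image of $\Hb(\cD_{ij})$. The bigraded ring
$I\otimes\Hb(K_v)$ contains $z_k$ and $\kappa_k$ for $k\neq i,j$. It also contains the
components of the Chern classes of the rank two summand, namely
\[
z_i+z_j,\quad\kappa_i+\kappa_j,\quad z_iz_j,\quad z_i\kappa_j+z_j\kappa_i,\quad
\kappa_i\kappa_j.
\]
All the classes $z_k,\kappa_k$ have even total degree and so commute. Put
$p_r=z_i^r+z_j^r$ and $a_r=z_i^r\kappa_i+z_j^r\kappa_j$. These lie in the ring for
$r=0,1$, and hence for all $r$, because both sequences satisfy the recursion
$X_{r+2}=(z_i+z_j)X_{r+1}-z_iz_jX_r$. So the ring contains
\[
z_i^r\kappa_i^2+z_j^r\kappa_j^2=a_0a_r-\kappa_i\kappa_jp_r.
\]
Take $r=\ell-1$ and apply $\int_v$.
\end{proof}

\subsection{A relation in rank $\ell$}
The cyclic permutation of $\ell$ coordinates imposes a condition on the image of
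$\res$ which cannot be seen in rank two.

\begin{lemma}\label{lem:relation}
Let $\ell$ be odd and $n\geq\ell$. If $\Theta$ lies in the image of $\res$, then
$(a,b)_v=0$ for all $a,b\in R^\times$.
\end{lemma}

\begin{proof}
Restricting to $\GL_\ell(R)$, we get a class $f\in\Hh^{2\ell}(\GL_\ell(R))$ which on
the diagonal matrices equals $\sum_{i=1}^\ell z_i^{\ell-1}\int_v\kappa_i^2$. Let
$t\colon\Z^2\to R^\times$ send the basis to $a,b$, and let $Y=B\Z^2$ be the
two-dimensional torus. With $\alpha,\beta$ the dual basis of $\Hh^1(Y)$ we have
$\kappa(t)=\alpha\otimes(a)+\beta\otimes(b)$, so
\[
\lambda:=\int_Y\int_v\kappa(t)^2=\pm2(a,b)_v.
\]
Let $V=\Z/\ell$ act on $Y^\ell$ by cyclic permutation. Using $t$, map $\Z^2\wr V$ to
the monomial matrices, and regard $f$ as an element of
$\Hh^{2\ell}(\Z^2\wr V)=\Hh^{2\ell}_V(Y^\ell)$.

The fixed set of $V$ is the diagonal $Y$. Its normal bundle is trivial, with fibre the
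sum of the non-trivial complex characters of $V$. Its equivariant Euler class is thus
$(\ell-1)!\,x^{\ell-1}=-x^{\ell-1}$, for any generator $x$ of $\Hh^2(V)$. By the
localization theorem, after inverting $x$ the class $f$ is the push-forward of
$f|_Y$ divided by the Euler class. Integration gives the usual fixed point formula
\begin{equation}\label{eq:fixed}
\int_Yf|_Y=-x^{\ell-1}\int_{Y^\ell}f\qquad\text{in }\Hh^{2\ell-2}(V).
\end{equation}
The integral on the right lies in $\Hh^0(V)$, so it can be computed after restriction
to $(\Z^2)^\ell$. There all $z_i$ vanish, and hence the right-hand side is zero.

On the left, $f|_Y$ is the pull-back of $f$ to $\Z^2\times V$, where $\Z^2$ acts by the
scalars $t$ and $V$ by the regular representation. Over $R$ this representation is the
direct sum of the characters $t\chi^j$ for $0\leq j<\ell$, where
$\chi\colon V\cong\mu_\ell$; the Vandermonde matrix which diagonalizes it lies in
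$\GL_\ell(R)$. Take $x=z(\chi)$, so that $z(t\chi^j)=jx$. The element
$\int_Y\int_v\kappa(t\chi^j)^2$ of $\Hh^0(V)$ equals $\lambda$, as one sees by
restriction to $\Z^2$. The left-hand side of \eqref{eq:fixed} is therefore
$\sum_j(jx)^{\ell-1}\lambda=-\lambda x^{\ell-1}$. Thus $\lambda=0$.
\end{proof}

\subsection{Non-vanishing}
The classes $y$ are compatible with stabilization in $n$. In particular, we can
evaluate $y$ on $\op{K}_2(R)=\Hh_2(\op{E}(R);\Z)$.

\begin{lemma}\label{lem:k2}
Assume that $S$ contains a finite place $v'\neq v$. There is an element
$\gamma\in\op{K}_2(R)$ with $y(\gamma)\neq0$ whose Hilbert symbols at all real places
are trivial. Moreover, $y\neq0$ in $\Hh^2(\GL_n(R))$ for $n\geq3$.
\end{lemma}

\begin{proof}
The class $y$ comes from $\GL(K_v)$. The group $\op{K}_2(K_v)$ is generated by the
symbols $\{a,b\}$, and $\{a,b\}$ is the class of the torus defined by the commuting
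matrices $\op{diag}(a,a^{-1},1)$ and $\op{diag}(b,1,b^{-1})$. On this torus the
$\kappa_i$ are $A+B$, $-A$, $-B$, where $A=\alpha\otimes(a)$ and
$B=\beta\otimes(b)$ have square zero. Their second elementary symmetric function is
$-AB$. Hence $y$ is the Hilbert symbol, up to a fixed sign.

Moore's reciprocity theorem \cite[Theorem 16.1]{milnor} gives an exact sequence
\[
\op{K}_2(K)\to\bigoplus_{w\text{ not complex}}\mu(K_w)\to\mu(K)\to1,
\]
in which each $\mu(K_w)$ surjects onto $\mu(K)$. So there is an element of
$\op{K}_2(K)$ whose norm residue symbol generates $\mu(K_v)$ and is trivial outside
$\{v,v'\}$. Its tame symbols outside $S$ vanish, so by the localization sequence it
comes from an element $\gamma\in\op{K}_2(R)$, as required.

For $n\geq3$ the image of the Steinberg group $\op{St}_n(R)$ in $\op{St}(R)$ contains
$\op{K}_2(R)$, by surjective stability for rings of dimension one, cf.\ \cite{vdk76}.
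This image is a perfect central extension of $\op{E}_n(R)$ by $\op{K}_2(R)$. Hence
$\Hh_2(\op{E}_n(R);\Z)\to\op{K}_2(R)$ is surjective, and $y\neq0$.
\end{proof}

At the prime $2$, the following torsion class takes the place of
Lemma~\ref{lem:relation}. Here $\op{c}_2$ is the topological Chern class.

\begin{proposition}\label{prop:even}
Let $\ell=2$ and $n\geq9$, and assume that $S$ contains a finite place $v'\neq v$. Then
$y^2+(-1,-1)_v\op{c}_2$ is a non-zero element of the kernel of $\res$.
\end{proposition}

\begin{proof}
For $\alpha\in\Hh^1(R^\times)$ we have $\alpha^2=\alpha(-1)x$, with $x$ the first Chern
class; both sides are additive in $\alpha$, and the identity is checked on the cyclic
factors of $R^\times$. Squaring \eqref{eq:y} and using bilinearity of the symbol gives
$\res(y^2)=(-1,-1)_v\sum_{i<j}x_ix_j$. So the class lies in the kernel.

View the element $\gamma$ of Lemma~\ref{lem:k2} as a map $S^2\to B\GL(R)^+$. The unit
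map sends the stable Hopf class $\eta$ to $\{-1\}\in\op{K}_1(\Z)$, so
$\gamma\circ\eta=\{-1\}\cdot\gamma$ in $\op{K}_3(R)$. By a theorem of Bass and Tate,
the real places give an isomorphism $\op{K}_3^{\rm M}(K)\cong(\Z/2)^{r_1}$, and
therefore $\{-1\}\cdot\gamma$ vanishes in $\op{K}_3^{\rm M}(K)$. By a theorem of
Soul\'e, $\op{K}_3(R)\to\op{K}_3(K)$ is injective. (For these two results cf.\
\cite[III.7.2 and V.6.8]{weibel}.) Hence $\gamma\circ\eta=0$, and $\gamma$ extends to a
map $\C\mathbb P^2\to B\GL(R)^+$.

The class $y$ pulls back to the generator of $\Hh^2(\C\mathbb P^2)$, so $y^2$ is
non-zero on the resulting element of $\Hh_4(\GL(R);\Z)$. The class $\op{c}_2$ vanishes
on it, because it is the reduction of an integral Chern class of a flat bundle, which
is rationally trivial. Finally, $\Hh_4(\GL_n(R);\Z)\to\Hh_4(\GL(R);\Z)$ is surjective
for $n\geq9$, by homological stability for Dedekind domains \cite{vdk80}.
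\end{proof}

\section{Hecke operators and Kummer extensions}\label{sec:hecke}

Fix $n\geq1$ and a non-zero \emph{principal} prime ideal $\fp$ of $R$. The group
$\mu_\ell$ embeds in $(R/\fp)^\times$, so $\#(R/\fp)\equiv1\bmod\ell$.

\subsection{Definition of the operators}
In this section an \emph{algebra} is a finite product $A$ of rings $\cO_{L,S}$. Let
$\cX(A)$ be the groupoid of $A$-modules which are free of rank $n$ over $R$. Such
modules are projective over $A$ and fall into finitely many isomorphism classes. Let
$\cY(A)$ be the groupoid of inclusions $P'\subset P$ of $A$-modules with $P\in\cX(A)$
and $P/P'\cong R/\fp$ as $R$-modules. Since $\fp$ is principal, $P'$ is again free over
$R$. So there are functors $\pi,\pi'\colon\cY(A)\to\cX(A)$ which send an inclusion to
$P$ and $P'$, respectively, and $\pi$ is a finite covering. Put
\[
T_\fp=\pi_!\circ\pi'^*\colon\Hb(\cX(A))\to\Hb(\cX(A)).
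\]
For $A=R$ this is the usual Hecke operator on $\Hb(\Gamma)$.

\begin{definition}
The algebra $A$ is \emph{Eisenstein} (for $n$ and $\fp$) if $T_\fp-n$ is nilpotent on
$\Hh^i(\cX(A))$ for every $i$.
\end{definition}

\begin{lemma}\label{lem:eis}
We have $\res\circ T_\fp=n\cdot\res$. In particular, if $\Hb(\Gamma)$ is torsion-free
over $\mathsf C$, then $R$ is Eisenstein.
\end{lemma}

\begin{proof}
Consider the torus $(R^\times)^n$ of a decomposition $P=\bigoplus L_i$. The restriction
of $T_\fp f$ to this torus is a sum of transfers, indexed by the orbits of the torus on
the hyperplanes in $P/\fp P$. By Lemma~\ref{lem:transfer}, only hyperplanes fixed by
$\mu_\ell^n$ contribute. These correspond to the $n$ submodules
$P'=\fp L_i\oplus\bigoplus_{j\neq i}L_j$. Each of them is stable under the torus, and a
generator of $\fp$ gives an equivariant isomorphism $P\cong P'$. So each contributes
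the restriction of $f$. The second claim follows from Proposition~\ref{prop:loc}(1).
\end{proof}

\subsection{Smith theory}
Smith theory was first combined with Hecke operators by Ash \cite{ash}, and the method
was developed in general by Treumann and Venkatesh \cite{treumann:venkatesh}. The
vanishing of transfers is used as in Venkatesh's derived Satake isomorphism
\cite{venkatesh}. We need a version for $S$-arithmetic groups which does not change the
level.

\begin{proposition}\label{prop:smith}
Let $A$ be an Eisenstein algebra. Then every direct factor of $A$ is Eisenstein, and so
is $A'=A[\xi]/(\xi^\ell-u)$ for every $u\in A^\times$.
\end{proposition}

\begin{proof}
The modules over a direct factor form a union of components of $\cX(A)$ which is
closed under $P\mapsto P'$. Restriction to it is surjective and commutes with $T_\fp$.
This proves the first claim.

The ring $A'$ is finite \'etale over $A$, so it is again an algebra in our sense.
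Multiplying $u$ by a power of $\ell^\ell$ does not change $A'$. We may thus assume that
each component of $u$ has infinite order.

(1) The infinite cyclic group $Z=\langle u\rangle$ is a central subgroup of the
automorphism group of each object of $\cX(A)$ and $\cY(A)$. Dividing the morphism sets
by $Z$, we get groupoids $\overline\cX(A)$ and $\overline\cY(A)$ and an operator
$T_\fp$ on $\Hb(\overline\cX(A))$. Up to homotopy, $\cX(A)\to\overline\cX(A)$ is an
oriented circle bundle, and its pull-back along either $\pi$ or $\pi'$ is
$\cY(A)\to\overline\cY(A)$. Hence $T_\fp$ acts on the Gysin sequence
\[
\Hh^{i-2}(\overline\cX(A))\to\Hh^i(\overline\cX(A))\to\Hh^i(\cX(A))\to
\Hh^{i-1}(\overline\cX(A)).
\]
By exactness and induction on $i$, the algebra $A$ is Eisenstein if and only if
$T_\fp-n$ is nilpotent on every $\Hh^i(\overline\cX(A))$. The same holds for $A'$, with
the same group $Z$.

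(2) Let $e\colon BV\times\overline\cX(A')\to\overline\cX(A)$ be the functor which
restricts scalars and lets the generator of $V=\Z/\ell$ act by $\xi$. We claim that
\begin{equation}\label{eq:equiv}
e^*\circ T_\fp=(1\otimes T_\fp)\circ e^*.
\end{equation}
The pull-back of $\pi$ along $e$ has as fibre over $P$ the set of $A$-submodules $P'$
with $P/P'\cong R/\fp$. It splits into two coverings, according to whether $\xi P'=P'$
or not. The transfer of the second one is zero by Lemma~\ref{lem:transfer}. The first
one is $BV\times\overline\cY(A')$, and on it the functor $(P'\subset P)\mapsto P'$ is
$e\circ(1\times\pi')$. This proves \eqref{eq:equiv}.

(3) An $A'$-module structure on $P\in\cX(A)$ is an element $\xi\in\op{Aut}_A(P)$ with
$\xi^\ell=u$. If $g\xi g^{-1}=u^j\xi'$ for two such elements, then taking $\ell$-th
powers shows $j=0$. So non-isomorphic $A'$-structures give non-conjugate homomorphisms
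$V\to\op{Aut}_A(P)/Z$, and their centralizers are the groups $\op{Aut}_{A'}(P)/Z$. By
Lemma~\ref{lem:adm} and Theorem~\ref{thm:lannes}, the adjoint
\[
T_V\Hb(\overline\cX(A))\to\Hb(\overline\cX(A'))
\]
of $e^*$ is surjective.

(4) Let $W\subset\Hb(\overline\cX(A'))$ consist of the classes killed by a power of
$T_\fp-n$. It is a submodule over the Steenrod algebra. By (1) and (2), the image of
$e^*$ lies in $\Hb(V)\otimes W$, so the image of its adjoint lies in $W$. By (3), $W$
is everything, and by (1), $A'$ is Eisenstein.
\end{proof}

\section{Cusp forms in rank two}\label{sec:cusp}

This section is needed only for Theorem~\ref{thm:cm}.

\begin{proposition}\label{prop:cusp}
Let $\ell=11$ or $\ell\geq17$, let $K$ be a CM field and let $R=\cO_K[1/\ell]$. There
is a principal prime $\fp$ such that $T_\fp-2$ is not nilpotent on
$\Hh^i(\GL_2(R))$ for some $i$.
\end{proposition}

\begin{proof}
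(1) The curve $X_0(\ell)$ has positive genus, and its Atkin--Lehner involution has a
fixed point. By the Riemann--Hurwitz formula, the involution has the eigenvalue $-1$ on
holomorphic differentials. So there is a newform of weight $2$ on $\Gamma_0(\ell)$ with
$a_\ell=1$, which means that its local component at $\ell$ is the Steinberg
representation. Let $\rho$ be its Galois representation at a prime $\lambda$ over
$\ell$, and let $\overline\rho$ be the semisimplified reduction, with values in
$\GL_2(\overline{\F}_\ell)$. It is odd and unramified outside $\ell$, and its
composition factors on inertia at $\ell$ are the trivial and the cyclotomic character.

If $\overline\rho$ were reducible, $\lambda$ would be an Eisenstein prime. This is
impossible, since by Mazur \cite[II.9.7]{mazur} the index of the Eisenstein ideal is
the numerator of $(\ell-1)/12$. Let $J$ be the projective image of $\overline\rho$. If
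its order were prime to $\ell$, inertia would have cyclic image of order
$\ell-1\geq10$. Then $J$ would be dihedral, and we would get an everywhere unramified
quadratic extension of $\Q$. By Dickson's classification, $J$ is therefore
$\op{PSL}_2(k)$ or $\op{PGL}_2(k)$ for a finite field $k$ of characteristic $\ell$.

The Galois closure $\widetilde K$ of $K$ is a CM field, so complex conjugation is
central in $\Gal(\widetilde K/\Q)$. It is not central in $J$. Hence the absolute Galois
group of $\widetilde K$ has non-trivial normal image in $J$, and this image contains
the perfect group $\op{PSL}_2(k)$. It follows that the image of the absolute Galois
group $G_H$ of the Hilbert class field $H$ of $K$ also contains $\op{PSL}_2(k)$. In
particular, $\overline\rho(G_H)$ contains an element of trace zero, and it spans the
matrix algebra. Put $a_\fq=\op{tr}\rho(\op{Frob}_\fq)$ for primes $\fq$ of $R$. By
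Chebotarev's theorem:
\begin{itemize}
\item[(a)] there is a principal prime $\fp$ with $a_\fp\equiv0\bmod\lambda$;
\item[(b)] every class in $\Pic(R)$ contains a prime $\fq$ with $a_\fq\neq0$.
\end{itemize}

(2) Classical newforms of weight at least $2$ admit base change to every totally real
field \cite{dieulefait}. Applying this to the maximal real subfield of $K$, followed by
quadratic base change \cite{langlands}, we get a cuspidal automorphic representation
$\Pi$ of $\op{PGL}_2$ over $K$. (For abelian $K$, \cite{langlands} suffices.) It is
unramified outside $S$ with Hecke eigenvalues $a_\fq$, it is Steinberg at the places
over $\ell$, and at infinity it is cohomological for trivial coefficients. So the
representation $\Pi_S$ of $G_S=\prod_{w\in S}\op{PGL}_2(K_w)$ has non-zero continuous
cohomology.

The forms in $\Pi$ which are spherical outside $S$ make up a copy of $\Pi_S$. By strong
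approximation they are functions on a union of quotients of
$\prod_{w\in S}\GL_2(K_w)$ indexed by $\Pic(R)$, and $T_\fq$ shifts the index by the
class of $\fq$. By (b), such a form is zero if it vanishes on the quotient with trivial
index. Hence $\Pi_S$ embeds in the cusp forms on $\overline\Gamma\backslash G_S$, where
$\overline\Gamma=\GL_2(R)/R^\times$, and $T_\fp$ acts on the image by $a_\fp$.

(3) The continuous cohomology of $G_S$ with coefficients in the smooth cusp forms on
$\overline\Gamma\backslash G_S$ injects into $\Hb(\overline\Gamma;\C)$, by
\cite[\S\S5--6]{bls}. The latter injects into $\Hb(\GL_2(R);\C)$, because
$\op{SL}_2(R)\to\overline\Gamma$ has finite kernel and cokernel. Both maps commute with
$T_\fp$. Thus $a_\fp$ is an eigenvalue of $T_\fp$ on
$\Hh^i(\GL_2(R);\Z)\otimes\C$ for some $i$. Now $\Hh^i(\GL_2(R);\Z)/\ell$ embeds in
$\Hh^i(\GL_2(R))$. If $T_\fp-2$ were nilpotent there, we would have
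$a_\fp\equiv2\bmod\lambda$, contradicting (a).
\end{proof}

\section{Consequences for Quillen's conjecture}\label{sec:quillen}

\subsection{The conjecture and earlier work}
In our notation the statement is as follows.

\begin{conjecture}[Quillen]
The $\mathsf C$-module $\Hb(\GL_n(R))$ is free.
\end{conjecture}

It holds for $\Z[1/2]$ in rank $2$ by Mitchell \cite{mitchell} and in rank $3$ by Henn
\cite{henn99}. In rank $2$ it holds for $\Z[\zeta_3,1/3]$ by Anton \cite{anton99} and
for $\Z[i,1/2]$ by Weiss, cf.\ \cite{henn19}. The negative results are the following.
\begin{itemize}
\item Dwyer \cite{dwyer}, using \cite{hls}, disproved the conjecture for $\Z[1/2]$ and
$n\geq32$. Henn and Lannes \cite{henn:lannes} lowered the bound to $14$.
\item Anton \cite{anton99} treated $\Z[\zeta_3,1/3]$ for $n\geq27$ by Dwyer's method.
Henn \cite{henn19} notes that the method also applies to $\Z[i,1/2]$ and $n=16$.
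\item For odd regular $\ell$ and large $n$, Anton \cite{anton01} showed that the
\'etale model does not compute the cohomology of $\GL_n(\Z[\zeta_\ell,1/\ell])$. In
\cite[Section 5.1]{anton09}, the failure of Quillen's conjecture for these rings in
some rank is derived from this and a further conjecture.
\item Counterexamples to the function field analogue are discussed in
\cite{rahm:wendt,wendt}.
\end{itemize}
The idea that cyclotomic class groups obstruct the conjecture is Dwyer's. He uses them
to compare maps from classifying spaces of cyclic groups into $B\GL_n(\Z[1/2])$ and
into its \'etale model. In Theorem~\ref{thm:class}, Hecke operators replace the \'etale
model, and this removes the restrictions on the ring. A different reduction to rank two
for the image of restriction to the diagonal matrices appears in \cite{anton03}.

\subsection{At least two finite places}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
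For $\ell=2$, combine Propositions~\ref{prop:even} and \ref{prop:loc}(1). Let $\ell$ be
odd and $n\geq\ell$, and suppose that $\Hb(\Gamma)$ is free. By Lemma~\ref{lem:extend}
and Proposition~\ref{prop:loc}(2), the class $\Theta$ lies in the image of $\res$. By
Lemma~\ref{lem:relation}, the Hilbert symbol at $v$ vanishes on $R^\times$, so
$\res(y)=0$ by \eqref{eq:y}. Then $y=0$ by Proposition~\ref{prop:loc}(1). Since
$n\geq3$, this contradicts Lemma~\ref{lem:k2}.
\end{proof}

\subsection{Class groups and the case of one finite place}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
Put $R'=\cO_{L,S}$. It is obtained from $R$ by a sequence of \'etale extensions
$A\subset A[\xi]/(\xi^\ell-u)$. In particular $R'$ is free over $R$, and $d$ is a power
of $\ell$. Let $B$ be the kernel of the norm $\op{Nm}\colon\Pic(R')\to\Pic(R)$. An
invertible $R'$-module with class in $B$ has trivial determinant over $R$ and is
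therefore free over $R$.

Let $c_0$ be the class in the hypothesis and put $c=c_0^d\cdot\op{Nm}(c_0)^{-1}$, where
the norm is extended to $R'$. Then $c$ lies in $B$, has order prime to $\ell$, and
still has trivial stabilizer. Choose a prime $\mathfrak P$ of degree one in the class
$c$. The prime $\fp$ of $R$ below it is principal and splits completely in $L$.

Suppose that $\Hb(\Gamma)$ is torsion-free for some $n\geq d$. Then $R$ is Eisenstein
by Lemma~\ref{lem:eis}. By Proposition~\ref{prop:smith} with $u=1$, so are $R^\ell$ and
$R\times R$. Applying the proposition repeatedly with units of the form $(u,1)$, and
discarding superfluous factors, we find that $R'\times R$ is Eisenstein.

Consider the components of $\cX(R'\times R)$ given by the modules $I\oplus R^{n-d}$
with $[I]\in B$. The submodules $P'$ of such a module are of two kinds. There are the
modules $\sigma(\mathfrak P)I\oplus R^{n-d}$ for $\sigma\in\Gal(L/K)$. The others
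correspond to hyperplanes in $(R/\fp)^{n-d}$; they are isomorphic to $I\oplus R^{n-d}$,
and their number is congruent to $n-d\equiv n$ modulo $\ell$. So the space of
$\F_\ell$-valued functions on $B$ is a quotient of $\Hh^0(\cX(R'\times R))$ on which
$T_\fp-n$ acts by
\[
\sum_{\sigma\in\Gal(L/K)}[\sigma c]\in\F_\ell[B].
\]
This element is non-zero, because the $\sigma c$ are distinct. It lies in the group
algebra of the prime-to-$\ell$ part of $B$, which is reduced, so it is not nilpotent.
Since $\F_\ell[B]$ acts faithfully on functions, this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:two} we may assume that $S$ contains exactly one finite place. Then
$R=\cO_K[1/\ell]$, and $K$ has a single prime over $\ell$. We construct an extension as
in Theorem~\ref{thm:class} with $d\leq n_\ell$.

(1) For $k\geq2$ with $\ell^k>32$, let $\zeta$ be a primitive $\ell^k$-th root of unity
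and put
\[
F_k=\Q(\zeta)\quad\text{if $\ell$ is odd},\qquad
F_k=\Q(\zeta-\zeta^{-1})\quad\text{if $\ell=2$}.
\]
This is a cyclic $\ell$-extension of $\Q(\zeta_\ell)$, obtained by successively
adjoining $\ell$-th roots of $\ell$-units. For $\ell=2$ its degree is $2^{k-2}$, and
the intermediate fields are generated by the $2$-units
$\zeta_{2^j}+\zeta_{2^j}^{-1}$ with $3\leq j<k$. The unique prime of $F_k$ over $\ell$
is principal, generated by $1-\zeta$ or $\zeta-\zeta^{-1}$, respectively.

Take the least such $k$ with $F_k\not\subset K$, and put $F=F_k$ and $L=KF$. If $k$ is
the first allowed value, then $[L:K]\leq[F:\Q(\zeta_\ell)]=n_\ell$. Otherwise
$F_{k-1}\subset K$, so that $[L:K]=\ell$ for odd $\ell$ and $[L:K]\leq4$ for $\ell=2$.
The group $\Gal(L/K)$ is a non-trivial subgroup of $\Gal(F/\Q(\zeta_\ell))$. Its unique
subgroup of order $\ell$ is generated by the automorphism induced by
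$\tau\colon\zeta\mapsto\zeta^{1+\ell^{k-1}}$.

(2) There is a class in $\op{Cl}(F)$ of order prime to $\ell$ which is moved by $\tau$.
Indeed, let $p\neq\ell$ be the prime provided by Proposition~\ref{prop:growth}. In a
cyclic extension of degree $\ell$, the invariants in the $p$-part of the class group
form the $p$-part of the class group of the base. Applied to the real subfields, this
shows that the $p$-part of $h^+$ does not decrease from $\Q(\zeta^\ell)$ to
$\Q(\zeta)$. So the $p$-part of the full class number increases, and $\tau$ acts
non-trivially on the $p$-part of $\op{Cl}(\Q(\zeta))$. This settles the case of odd
$\ell$. For $\ell=2$ the prime $p$ is odd, and $\tau$ acts non-trivially on the minus
part. Hence there is a non-trivial class of $p$-power order which is inverted both by
$\tau$ and by complex conjugation. It is fixed by their product, whose fixed field is
$F$, and so it comes from the $p$-part of $\op{Cl}(F)$.

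(3) The norm $\op{Cl}(L)\to\op{Cl}(F)$ factors through $\Pic(\cO_L[1/\ell])$, because
the prime of $F$ over $\ell$ is principal. By class field theory its cokernel is
$\Gal(F'/F)$, where $F'$ is the intersection of $L$ with the Hilbert class field of
$F$. The primes of $L$ over $\ell$ are conjugate under $\Gal(L/K)$. So their number $g$
is a power of $\ell$, they all have the same local degree $e$ over $F$, and $[L:F]=ge$.
The principal prime over $\ell$ splits completely in $F'$, so $e$ divides $[L:F']$.
Hence $[F':F]$ divides $g$.

The norm is therefore surjective on prime-to-$\ell$ parts. It is equivariant for
$\Gal(L/K)$, so the class from (2) lifts to an element of $\Pic(\cO_L[1/\ell])$ of
order prime to $\ell$ which is moved by $\tau$. This element has trivial stabilizer,
and Theorem~\ref{thm:class} applies.
\end{proof}

\subsection{CM fields}

\begin{proof}[Proof of Theorem~\ref{thm:cm}]
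For $n=1$ we have $\Hb(\Gamma)=\Hb(\cD)$, which is free. Suppose that $\Hb(\Gamma)$ is
torsion-free for some $n\geq2$, and let $\fp$ be the prime from
Proposition~\ref{prop:cusp}. As above, $R\times R$ is Eisenstein. The component of
$R^2\oplus R^{n-2}$ in $\cX(R\times R)$ is closed under $P\mapsto P'$. On the subspace
$\Hb(\GL_2(R))\otimes1$ of its cohomology, $T_\fp-n$ acts as the operator $T_\fp-2$ of
$\GL_2(R)$. So the latter is nilpotent in every degree, a contradiction.
\end{proof}

\begin{remark}
If $S$ has one finite place, or if $\ell=2$, or in the situation of
Theorem~\ref{thm:cm}, the proofs give non-zero torsion. By
Proposition~\ref{prop:loc}(1), the cohomology is then not detected on the split tori,
and in particular not on the diagonal matrices.
\end{remark}

\appendix

\section{Growth of class numbers in cyclotomic towers}\label{sec:app}

Let $h_k$ be the relative class number of $\Q(\zeta_{\ell^k})$.

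\begin{proposition}\label{prop:growth}
If $k\geq2$ and $\ell^k>32$, there is a prime $p\neq\ell$ which divides $h_k$ to a
higher power than it divides $h_{k-1}$.
\end{proposition}

For fixed $\ell$ and large $k$ this is a well-known consequence of Iwasawa's formula
and the growth of $h_k$. We need it in every layer, including $k=2$ for irregular
$\ell$. We use the notation
\[
m=\ell^k,\qquad\phi=\varphi(m),\qquad\phi'=\phi/\ell,\qquad
\delta=m\,\ell^{-1/(\ell-1)}\geq m/2,
\]
so that $\delta^\phi$ is the absolute discriminant of $\Q(\zeta_m)$. Put
$f(a)=\{a/m\}-\frac12$ for $a\in(\Z/m)^\times$. For an odd character $\chi$ modulo $m$,
primitive or not, let $\beta_\chi=\frac12B_{1,\chi}=\frac12\sum_a\chi(a)f(a)$. The
class number formula \cite[Chapter 4]{washington} reads
\begin{equation}\label{eq:cnf}
h_k=w\prod_{\chi\text{ odd}}|\beta_\chi|
=w\prod_{\chi\text{ odd}}\frac{\sqrt{\op{cond}\chi}}{2\pi}\,|L(1,\chi)|,
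\end{equation}
where $w=2m$ for odd $\ell$ and $w=m$ for $\ell=2$.

\subsection{Archimedean estimates}
We have $\sum_af(a)^2=\phi/12-(\ell-1)/(6m)\leq\phi/12$. By Parseval's identity the
mean of the $|\beta_\chi|^2$ is at most $\phi/24$. The inequality of arithmetic and
geometric means gives the classical bound
\begin{equation}\label{eq:upper}
h_j\leq2\ell^j\bigl(\varphi(\ell^j)/24\bigr)^{\varphi(\ell^j)/4}\qquad(\ell^j>2).
\end{equation}
Lower bounds like the following are due to Masley and Montgomery
\cite{masley:montgomery}. The constant matters to us, so we give a proof, treating the
zeros by Stark's method \cite{stark}.

\begin{lemma}\label{lem:lower}
If $k\geq2$ and $m>256$, then $h_k\geq m^{-1}(\delta/66)^{\phi/4}$.
\end{lemma}

\begin{proof}
Consider the entire function
$\Lambda(s)=s(s-1)\bigl((\delta/2\pi)^s\Gamma(s)\bigr)^{\phi/2}\zeta_{\Q(\zeta_m)}(s)$.
By the Hadamard product and the functional equation,
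$\Lambda'/\Lambda(s)=\sum_\rho\op{Re}(s-\rho)^{-1}$ for real $s\geq1$, the sum being
over the zeros. Put $\varepsilon=1/(\phi\log\delta)\leq1/(2m)$, $s=1+\varepsilon$ and
$t_\rho=\varepsilon\op{Re}(s-\rho)^{-1}>0$. The logarithmic derivative of the zeta
function at $s$ is negative, and so is
$1/s+\frac\phi2(\Gamma'/\Gamma(s)-\log2\pi)$. Hence $\sum t_\rho\leq3/2$.

A zero with $t_\rho>3/4$ would be real and simple, with $1-\rho<\varepsilon/3$. It
would therefore be a zero of $L(s,\chi)$ for a quadratic character $\chi$, of conductor
$c\leq\sqrt m$. Dirichlet's class number formula gives $L(1,\chi)\geq1/(2\sqrt c)$, and
partial summation gives $|L'(\sigma,\chi)|\leq2c$ for $\frac12\leq\sigma\leq1$. So
$1-\rho\geq\frac14c^{-3/2}\geq1/(4m)$, a contradiction.

Since $1-t\geq4^{-4t/3}$ for $0\leq t\leq3/4$, we obtain
\[
\frac{\Lambda(1)}{\Lambda(s)}=\prod_\rho\Bigl|1-\frac{\varepsilon}{s-\rho}\Bigr|
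\geq\prod_\rho(1-t_\rho)\geq\frac1{16}.
\]
As $\zeta_{\Q(\zeta_m)}(s)\geq1$ and
$(\delta/2\pi)^\varepsilon\Gamma(1+\varepsilon)\geq1$, this gives
$\prod_{\chi\neq1}L(1,\chi)\geq\varepsilon/16$.

For even $\chi\neq1$ we have $L(1,\chi)=\sum_{0<a<m/2}\chi(a)C_a$, where
\[
0<C_a=\frac1a+\sum_{j\geq1}\Bigl(\frac1{jm+a}+\frac1{jm-a}-\frac2{jm}\Bigr)
\leq\frac1a+\frac{2a}{m^2}.
\]
Thus $\sum C_a^2\leq\pi^2/6+5/(2m)\leq1.66$, and the sum of the $|L(1,\chi)|^2$ over
these $\phi/2-1$ characters is at most $1.66\,\phi/2$. So the product of their
$|L(1,\chi)|$ is at most $2\cdot1.66^{\phi/4}$. The product of the conductors of the
odd characters is at least $\delta^{\phi/2}$, because the square of the discriminant of
the real subfield divides $\delta^\phi$. Since $4\pi^2\cdot1.66<66$,
formula \eqref{eq:cnf} gives $h_k\geq\frac{m\varepsilon}{32}(\delta/66)^{\phi/4}$.
Finally, $m\varepsilon/32\geq1/(32\log m)\geq1/m$.
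\end{proof}

\subsection{The $\ell$-part}
Let $\nu$ be the valuation on $\overline{\Q}_\ell$ with $\nu(\ell)=1$, and put
$r=h_k/h_{k-1}$. The differences $D_\theta$ in the next proof are of the kind that
occurs in Iwasawa's criterion for $\mu>0$, cf.\ \cite[Chapter 7]{washington}. We bound
them simultaneously by Hadamard's inequality.

\begin{lemma}\label{lem:ladic}
For odd $\ell$ and $k\geq2$ we have
$\ell^{\nu(r)}\leq\bigl(\ell\,h_1\,(7\ell/24)^{(\ell-1)/4}\bigr)^{\phi'}$.
\end{lemma}

\begin{proof}
Write $(\Z/m)^\times=\Delta\times P$ with $\#\Delta=\ell-1$ and $P$ an $\ell$-group,
and let $\tau=1+m/\ell\in P$. Let $\Delta_0$ be a set of $s=(\ell-1)/2$ representatives
for $\Delta/\pm1$. Below, $\theta$ runs over the $s$ odd characters
$\Delta\to\Z_\ell^\times$, and $\omega$ is the Teichm\"uller character. Put
\[
F_\theta(a)=\sum_{\eta\in\Delta_0}\theta(\eta)f(\eta a),\qquad
D_\theta(a)=F_\theta(a)-F_\theta(a\tau),\qquad
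\mu_\theta=\min_a\nu(D_\theta(a)).
\]
Then $D_\theta(\eta a)=\theta(\eta)^{-1}D_\theta(a)$ for $\eta\in\Delta$, and
$\beta_{\theta\psi}=\sum_{a\in P}\psi(a)F_\theta(a)$ for characters $\psi$ of $P$. The
$\phi'$ faithful characters $\psi$ are conjugate over $\Q_\ell$. So for these,
$\nu_\theta=\nu(\beta_{\theta\psi})\in\frac1{\phi'}\Z$ does not depend on $\psi$, and
\eqref{eq:cnf} gives $\nu(r)=1+\phi'\sum_\theta\nu_\theta$.

For faithful $\psi$, the map $\psi\colon\Q_\ell[P]\to\Q_\ell(\psi)$ has as kernel the
$\tau$-invariant elements, and it sends $\Z_\ell[P]$ onto the ring of integers. Since
$\beta_{\theta\psi}\neq0$, it follows that $D_\theta\neq0$ and
$\lfloor\nu_\theta\rfloor\leq\mu_\theta$. We also note that
\begin{equation}\label{eq:diff}
f(b)-f(b\tau)\in\{-j/\ell,\;1-j/\ell\}\qquad\text{if }b\equiv j\bmod\ell,\quad0<j<\ell.
\end{equation}

For $\theta=\omega^{-1}$, \eqref{eq:diff} gives $\ell D_\theta(a)\equiv-sa\bmod\ell$.
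So $\mu_\theta=-1$, whence $\nu_\theta<0$ and $\phi'\nu_\theta\leq-1$. For
$\theta\neq\omega^{-1}$ the function $F_\theta$ has values in $\Z_\ell$, because
$f(\eta a)\equiv\omega(\eta)a/m$ modulo $\Z_\ell$. Hence $\beta_{\theta\psi}$ and
$\beta_\theta$ are integral and congruent modulo the maximal ideal. So $\nu_\theta=0$
unless $\ell$ divides $\beta_\theta$. By \eqref{eq:cnf} for $k=1$ and
$\nu(\beta_{\omega^{-1}})\geq-1$, this happens for at most $\nu(h_1)$ characters.
Altogether,
\[
\nu(r)\leq\phi'\sum_{\theta\neq\omega^{-1}}\nu_\theta
\leq\phi'\Bigl(\nu(h_1)+\sum_{\theta\neq\omega^{-1}}\mu_\theta\Bigr)
=\phi'\Bigl(\nu(h_1)+1+\sum_\theta\mu_\theta\Bigr).
\]

The functions $D_\theta$ are non-zero and transform by distinct characters of $\Delta$,
so they are linearly independent. Choose $a_1,\dots,a_s$ such that the matrix
$(D_\theta(a_i))$ is non-singular. It is the product of
$(\theta(\eta))\in\GL_s(\Z_\ell)$ with the matrix
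$M=(f(\eta a_i)-f(\eta a_i\tau))_{\eta\in\Delta_0,\,i}$. Therefore
$\sum_\theta\mu_\theta\leq\nu(\det M)$. By \eqref{eq:diff}, $\det M$ is a non-zero
element of $\Z[1/\ell]$, and the squared length of each column of $M$ is at most
\[
\sum_{j=s+1}^{\ell-1}\frac{j^2}{\ell^2}\leq\frac1{\ell^2}\int_{\ell/2}^{\ell}x^2\,dx
=\frac{7\ell}{24}.
\]
Hadamard's inequality gives $\ell^{\nu(\det M)}\leq|\det M|\leq(7\ell/24)^{s/2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:growth}]
Suppose that there is no such prime. Then $h_k\leq\ell^{\nu(r)}h_{k-1}$. If $\ell$ is
regular, which includes all $\ell<37$, then $\nu(r)=0$ by a theorem of Iwasawa
\cite[Theorem 10.4]{washington}.

The cases with $m\leq256$ are $m=49$, $64$, $81$, $121$, $125$, $128$, $169$, $243$ and
$256$. Here $\ell$ is regular, and the table of relative class numbers in
\cite{washington} shows $h_k>h_{k-1}$, a contradiction. From now on $m>256$, so that
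$\phi\geq256$ and $\delta\geq160$.

Let $\ell<1000$. Since $\phi'\leq\delta/2$ and $\phi'\leq\phi/2$, the bound
\eqref{eq:upper} gives $h_{k-1}\leq m(\delta/48)^{\phi/8}$. Together with
Lemma~\ref{lem:lower} this yields
\[
1.76^{\phi/8}\leq(48\delta/66^2)^{\phi/8}\leq m^2\ell^{\nu(r)}.
\]
For regular $\ell$ this is false, because $m\leq2\phi$ and $\phi\geq256$. For irregular
$\ell<1000$, the computations of Iwasawa and Sims \cite{iwasawa:sims} show that
$\nu(r)$ equals the index of irregularity, which is at most $3$ in this range, cf.\
also \cite[Corollary 10.17 and Tables]{washington}. The right-hand side is then at most
$(2\phi)^4$ and $\phi\geq36\cdot37$, so the inequality is again false.

Let $\ell>1000$. We have $7\ell^2/24^2\leq m/82$ and $\phi'/24\leq m/82$. So
Lemma~\ref{lem:ladic} and the bound \eqref{eq:upper} for $h_1$ and $h_{k-1}$ give
\[
h_k\leq(2\ell^2)^{\phi'}\Bigl(\frac m{82}\Bigr)^{(\ell-1)\phi'/4}\cdot
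m\Bigl(\frac m{82}\Bigr)^{\phi'/4}
=m\,(2\ell^2)^{\phi'}\Bigl(\frac m{82}\Bigr)^{\phi/4}.
\]
Comparing with Lemma~\ref{lem:lower} and raising to the power $4/\phi$, we get
\[
\frac{82}{66}\leq\ell^{1/(\ell-1)}\,m^{8/\phi}\,(2\ell^2)^{4/\ell}.
\]
For $\ell>1000$ the three factors are less than $1.01$, $1.001$ and $1.07$. Their
product is less than $1.1$, whereas $82/66>1.24$. This contradiction completes the
proof.
\end{proof}

\begin{thebibliography}{BLS96}

\bibitem[Ant99]{anton99} M.~F. Anton, \emph{On a conjecture of Quillen at the prime 3},
J. Pure Appl. Algebra 144 (1999), 1--20.

\bibitem[Ant01]{anton01} M.~F. Anton, \emph{\'Etale approximations and the mod $\ell$
cohomology of $\GL_n$}, in: Cohomological methods in homotopy theory (Bellaterra,
1998), Birkh\"auser, 2001, 1--10.

\bibitem[Ant03]{anton03} M.~F. Anton, \emph{An elementary invariant problem and general
linear group cohomology restricted to the diagonal subgroup}, Trans. Amer. Math. Soc.
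355 (2003), 2327--2340.

\bibitem[Ant09]{anton09} M.~F. Anton, \emph{Homological symbols and the Quillen
conjecture}, J. Pure Appl. Algebra 213 (2009); arXiv:0804.3553.

\bibitem[Ash03]{ash} A.~Ash, \emph{Smith theory and Hecke operators}, J. Algebra 259
(2003).

\bibitem[BLS96]{bls} A.~Borel, J.-P. Labesse and J.~Schwermer, \emph{On the cuspidal
cohomology of $S$-arithmetic subgroups of reductive groups over number fields},
Compositio Math. 102 (1996).

\bibitem[BS76]{borel:serre} A.~Borel and J.-P. Serre, \emph{Cohomologie d'immeubles et
de groupes $S$-arithm\'etiques}, Topology 15 (1976).

\bibitem[CS74]{chang:skjelbred} T.~Chang and T.~Skjelbred, \emph{The topological Schur
lemma and related results}, Ann. of Math. 100 (1974).

\bibitem[Die15]{dieulefait} L.~Dieulefait, \emph{Automorphy of $\op{Symm}^5(\GL(2))$
and base change}, J. Math. Pures Appl. 104 (2015).

\bibitem[Dwy98]{dwyer} W.~G. Dwyer, \emph{Exotic cohomology for $\GL_n(\Z[1/2])$},
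Proc. Amer. Math. Soc. 126 (1998), 2159--2167.

\bibitem[Gro68]{grothendieck} A.~Grothendieck, \emph{Classes de Chern et
repr\'esentations lin\'eaires des groupes discrets}, in: Dix expos\'es sur la
cohomologie des sch\'emas, North-Holland, 1968.

\bibitem[Hen96]{henn96} H.-W. Henn, \emph{Commutative algebra of unstable $K$-modules,
Lannes' $T$-functor and equivariant mod-$p$ cohomology}, J. reine angew. Math. 478
(1996).

\bibitem[Hen99]{henn99} H.-W. Henn, \emph{The cohomology of $\op{SL}(3,\Z[1/2])$},
K-Theory 16 (1999).

\bibitem[Hen19]{henn19} H.-W. Henn, \emph{On the mod-2 cohomology of
$\op{SL}_3(\Z[\frac12,i])$}, Tunisian J. Math. 1 (2019); arXiv:1702.05032.

\bibitem[HL08]{henn:lannes} H.-W. Henn and J.~Lannes, \emph{Exotic classes in the mod 2
cohomology of $\GL_n(\Z[1/2])$}, Enseign. Math. 54 (2008).

\bibitem[HLS95]{hls} H.-W. Henn, J.~Lannes and L.~Schwartz, \emph{Localizations of
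unstable $A$-modules and equivariant mod $p$ cohomology}, Math. Ann. 301 (1995).

\bibitem[IS66]{iwasawa:sims} K.~Iwasawa and C.~C. Sims, \emph{Computation of invariants
in the theory of cyclotomic fields}, J. Math. Soc. Japan 18 (1966).

\bibitem[vdK76]{vdk76} W.~van der Kallen, \emph{Injective stability for $\op{K}_2$},
in: Algebraic K-theory (Evanston, 1976), Lecture Notes in Math. 551, Springer, 1976.

\bibitem[vdK80]{vdk80} W.~van der Kallen, \emph{Homology stability for linear groups},
Invent. Math. 60 (1980).

\bibitem[Lan80]{langlands} R.~P. Langlands, \emph{Base change for $\GL(2)$}, Ann. of
Math. Studies 96, Princeton, 1980.

\bibitem[MM76]{masley:montgomery} J.~M. Masley and H.~L. Montgomery, \emph{Cyclotomic
fields with unique factorization}, J. reine angew. Math. 286/287 (1976).

\bibitem[Maz77]{mazur} B.~Mazur, \emph{Modular curves and the Eisenstein ideal}, Publ.
Math. IH\'ES 47 (1977).

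\bibitem[Mil71]{milnor} J.~Milnor, \emph{Introduction to algebraic K-theory}, Ann. of
Math. Studies 72, Princeton, 1971.

\bibitem[Mit92]{mitchell} S.~A. Mitchell, \emph{On the plus construction for
$B\GL\,\Z[\frac12]$ at the prime 2}, Math. Z. 209 (1992).

\bibitem[Qui71]{quillen} D.~Quillen, \emph{The spectrum of an equivariant cohomology
ring I, II}, Ann. of Math. 94 (1971), 549--602.

\bibitem[RW15]{rahm:wendt} A.~D. Rahm and M.~Wendt, \emph{A refinement of a conjecture
of Quillen}, C. R. Math. Acad. Sci. Paris 353 (2015), 779--784.

\bibitem[Sou79]{soule} C.~Soul\'e, \emph{K-th\'eorie des anneaux d'entiers de corps de
nombres et cohomologie \'etale}, Invent. Math. 55 (1979).

\bibitem[Sta74]{stark} H.~M. Stark, \emph{Some effective cases of the Brauer--Siegel
theorem}, Invent. Math. 23 (1974).

\bibitem[TV16]{treumann:venkatesh} D.~Treumann and A.~Venkatesh, \emph{Functoriality,
Smith theory, and the Brauer homomorphism}, Ann. of Math. 183 (2016).

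\bibitem[Ven19]{venkatesh} A.~Venkatesh, \emph{Derived Hecke algebra and cohomology of
arithmetic groups}, Forum Math. Pi 7 (2019).

\bibitem[Was97]{washington} L.~C. Washington, \emph{Introduction to cyclotomic fields},
2nd ed., Graduate Texts in Math. 83, Springer, 1997.

\bibitem[Wei13]{weibel} C.~A. Weibel, \emph{The K-book}, Graduate Studies in Math. 145,
Amer. Math. Soc., 2013.

\bibitem[Wen16]{wendt} M.~Wendt, \emph{On the cohomology of $\GL_3$ of elliptic curves
and Quillen's conjecture}, arXiv preprint, September 2016.

\end{thebibliography}

\end{document}
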